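\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbf C}\newcommand{\GG}{\mathcal G}\newcommand{\LL}{\mathfrak L}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\End}{\mathrm{End}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{thm}{Theorem}\newtheorem{prop}{Proposition}\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}

\title{Selmer groups, modular curves, and torsion points of order $3^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a point of order $3^n$ on an elliptic curve without complex multiplication over a number field of degree $d$ satisfies $3^n\le Cd^{2/3}$, with an effective absolute constant $C$. The main step is a vanishing theorem for the Selmer groups of twisted newforms of $3$-power level, uniform in the newform.
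\end{abstract}

\section{Introduction}

In \cite{merel}, L.~Merel bounded the torsion of elliptic curves over number fields in terms of the degree $d$ of the field. For a point of order $3^n$, P.~Parent \cite{parent} obtained $3^n\le65(5^d-1)(2d)^6$, and we know of no published bound that is polynomial in $d$ (see \cite{cp}). Curves with complex multiplication (CM) by $\Q(\sqrt{-2})$ have points with $3^n\gg d$, so a bound for all curves is at best linear. M.~Hindry and J.~Silverman \cite{hs} asked whether curves without CM obey the much smaller bound $O(\sqrt{d\log\log d})$. Recently M.~Derickx and M.~Stoll \cite{ds}, refining \cite{dkss}, combined gonality with quotients of rank zero to get a linear bound for prime orders, assuming conjectures on the vanishing of central $L$-values.

Here we show unconditionally that the $3$-power torsion of curves without CM lies a fixed power below the linear bound: $3^n\ll d^{2/3}$ (Theorem~\ref{main}). We first prove that a newform of level $3^m$ with primitive character has trivial Selmer group after any twist of conductor $3^c$, once $c-m$ exceeds an absolute constant (Theorem~\ref{twist}). We turn this into lower bounds for the degree of a curve in terms of its $3$-adic Galois image (Theorem~\ref{ineq}), and conclude by a computation with Lie lattices. This does not fully answer the question of Hindry and Silverman: we treat only the prime $3$, and we do not reach the exponent $1/2$.

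\section{The Selmer groups of $3$-power level}

By a newform we mean one of weight $2$ whose level is a power of $3$. Fix an embedding $\overline\Q\subset\overline\Q_3$ and let $v$ be the valuation with $v(3)=1$. Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $\{3,\infty\}$, and $\omega$ its character of order $2$.

For a newform $g$, let $V_g$ be the associated two-dimensional constituent of the $3$-adic Tate module. It is odd and irreducible, with Hodge--Tate weights $0$ and $1$. Write $H^1_f(V_g)\subset H^1(G_S,V_g)$ for the Bloch--Kato Selmer group. An abelian variety over $\Q$ has finitely many rational points if its Tate module is made of representations $V_g$ with $H^1_f(V_g)=0$.

Every two-dimensional mod $3$ representation of $G_S$ is reducible (Serre \cite[p.~710]{serre3}). So the reduction of $V_g$ has constituents $1$ and $\omega$. The groups $H^1(G_S,\F_3)$ and $H^1(G_S,\mu_3)$ have order $3$, the second being generated by the Kummer class of $3$. The Euler characteristic formula and d\'evissage then give
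\begin{equation}\label{h2}
H^2(G_S,T)=0
\end{equation}
for every finitely generated $\Z_3$-module $T$ with composition factors $1$ and $\omega$. This puts us in the setting of Mazur's Eisenstein descent \cite{mazur}.

\begin{prop}\label{sign}
1) For every newform $g$, the space $H^1(G_S,V_g)$ has dimension $1$.

2) If $g$ has trivial character and root number $+1$, then $H^1_f(V_g)=0$.
\end{prop}

\begin{proof}
Part 1) follows from \eqref{h2} and the Euler characteristic formula. For 2), Nekov\'a\v r \cite[Theorem~B]{nek} proved that $\dim H^1_f(V_g)\equiv\mathrm{ord}_{s=1}L(g,s)\pmod2$ for every newform of weight $2$ and trivial character, at every odd prime. So the dimension is even and at most $1$.
\end{proof}

When the character is non-trivial there is no sign to use. The next theorem replaces it. For one fixed form and $c$ large the finiteness of rational points is known by Rohrlich \cite{rohr} and Kato \cite{kato2}. We need the threshold to be uniform.

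\begin{thm}\label{twist}
There is an absolute constant $L\ge1$ with the following property. Let $f$ be a newform of level $3^m$ whose character has conductor $3^m$, and let $\chi$ be a Dirichlet character of conductor $3^c$ with $c\ge m+L$. Then $H^1_f(V_{f\otimes\chi})=0$.
\end{thm}

We defer the proof to \S\ref{proof}. These twists can be recognized on a finite group of bounded order. Put $U_j=1+3^jM_2(\Z_3)$ and let $\mathbf e$ be the standard character of $\Q_3/\Z_3$. For $c\ge4L+2$, $b\in\Z_3$ and $u\in\Z_3^\times$, define a character of $U_{c-2L-1}/U_c$ by
\begin{equation}\label{theta}
\theta^u(1+Y)=\mathbf e\bigl(3^{-c}u\,\tr(\beta Y)\bigr),\qquad \beta=\mat1b0{1+3^L}.
\end{equation}

\begin{cor}
If the local component $\pi$ at $3$ of a newform $g$ contains $\theta^u$, then $H^1_f(V_g)=0$.
\end{cor}

\begin{proof}
Put $m=c-L$. The eigenvectors ${}^t(1,0)$ and ${}^t(b,3^L)$ of $\beta$ span a lattice $\Lambda'$ between $3^L\Z_3^2$ and $\Z_3^2$. Hence $U'=1+3^{m-1}\End\Lambda'$ lies in $U_{c-2L-1}$. In this eigenbasis, $\theta^u$ restricts to $U'$ as
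\[1+Y\longmapsto\chi_0(\det(1+Y))\,\mathbf e(3^{-m}uY_{22}),\]
for a character $\chi_0$ of conductor $3^c$. So $\pi\otimes\chi_0^{-1}$ contains a split fundamental stratum. By \cite[\S14]{bh}, its Jacquet module contains the restriction of that stratum to the diagonal torus. Thus $\pi$ is a principal series whose two characters have conductor $3^c$ and whose ratio has conductor $3^m$. This means that $g=f\otimes\chi$ as in Theorem~\ref{twist}.
\end{proof}

\section{The torsion points of order $3^n$}

All implied constants below are absolute and effective.

\subsection{The Galois image and two inequalities}

Let $X(3^c)$ be the curve over $\Q$ that classifies elliptic curves with a basis of the $3^c$-torsion. It has $2\cdot3^{c-1}$ geometric components, permuted transitively by the Galois group, and $\GL_2(\Z/3^c)$ acts on it over $\Q$. For a divisor $Z$ let $\|Z\|$ be the sum of the absolute values of its coefficients. The following argument is due to \cite{dkss}; see also \cite{ds}.

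\begin{lem}\label{gon}
Let $Z\ne0$ be a $\Q$-rational divisor on $X_0(3^a)$ (resp.\ $X(3^c)$), supported on non-cuspidal points without CM. Suppose it has degree zero on each component and its class is torsion. Then $\|Z\|\gg3^a$ (resp.\ $\|Z\|\gg3^{4c}$).
\end{lem}

\begin{proof}
Rational torsion injects under reduction modulo $5$. By the Eichler--Shimura relation, $Z'=(T_5-1-5\langle5\rangle)Z$ is therefore principal.

The $5$-isogeny graph of a curve without CM is a tree. Take a vertex $j$ under the support of $Z$ that is farthest from a base vertex, and a neighbour $j'$ still farther out. The part of $Z'$ over $j'$ is a copy of the part of $Z$ over $j$, so $Z'\neq0$. Being rational, $Z'$ is non-zero on every component.

By Abramovich \cite{abr}, the gonality of a congruence modular curve is at least $7/800$ times its index in $\mathrm{PSL}_2(\Z)$. Since $\|Z'\|\le12\|Z\|$, the lemma follows.
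\end{proof}

Let $E$ be an elliptic curve over $\overline\Q$ without CM, and $V=T_3E\otimes\Q_3$. Let $G_E$ be the group of $\sigma\in G_\Q$ for which there is an isogeny $\phi_\sigma:\sigma E\to E$ of $3$-power degree. As $\phi_\sigma$ is unique up to $\pm3^\Z$, the maps $\phi_\sigma\circ\sigma$ define a continuous homomorphism $G_E\to\GL(V)/{\pm3^\Z}$. We denote its image by $\GG$ and put
\[\ell=\log_3[G_\Q:G_E].\]

The curves joined to $E$ by isogenies of $3$-power degree correspond bijectively to the vertices of the tree of lattices in $V$. The points of $X_0(3^a)$ over them are the oriented paths of length $a$. The points of $X(3^c)$ over them are the lattices $\Lambda$ with a basis of $\Lambda/3^c\Lambda$, taken modulo $\pm3^\Z$. The degree of such a point is $3^\ell$ times the size of its $\GG$-orbit.

The compact group $\GG$ fixes a point of the tree. So it has a subgroup of bounded index inside some $1+3\End\Lambda_0$, and this subgroup is a torsion-free pro-$3$ group of rank at most $4$. By \cite[Theorems 3.10 and 4.5]{ddms}, it has a uniform subgroup of bounded index. Thus $\GG$ has a subgroup $\exp\LL$ of index at most an absolute constant $N$, where $\LL\subset\End V$ is a Lie algebra over $\Z_3$. The map $\exp$ preserves Haar measure \cite[Ch.~4]{ddms}, and $\LL$ has rank $4$ by Serre's open image theorem \cite{serre}.

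The eigenvalues of every $\xi\in\LL$ are divisible by $3$. Hence $\exp\xi$ is a $\Z_3$-linear combination of $1$ and $\xi$, and $\xi$ is a $\Z_3$-linear combination of $Y$ and $Y^2$, where $Y=\exp\xi-1$. In a given basis we write $\xi=\mat hxyt$.

\begin{thm}\label{ineq}
1) Suppose that in some basis $x(\LL)\subset\Z_3$ and $y(\LL)\subset3^a\Z_3$, with $a\ge0$. Then $\ell\ge a-O(1)$.

2) Suppose that in some basis $\LL\subset3^s\Z_3\,\xi_0+3^cM_2(\Z_3)$, where $0\le s\le c$ and $\xi_0\in M_2(\Z_3)$ is not scalar modulo $3$. Then $\ell\ge3c+s-O(1)$.
\end{thm}

\begin{proof}
We may assume that $a$ and $c$ are large.

1) The diagonal entries are integral, because $h+t$ and $ht$ are. So $\exp\LL$ fixes a path of length $a$. Let $o$ be a point of the tree fixed by $\GG$. After removing one end if necessary, the point of the path nearest to $o$ is not its midpoint. Then no element of $\GG$ reverses a subpath of positive length with the same midpoint.

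Now remove one vertex from both ends repeatedly. The stabilizers increase and have index at most $N$. After boundedly many steps we therefore reach a path $I$, of length $a'=a-O(1)$, with the same stabilizer as the path $I^\circ$ obtained from it by one more step.

Let $D$ be the Galois orbit of $I$ on $X_0(3^{a'})$. Let $p_1,p_2$ be the two degeneracy maps to $X_0(3^{a'-1})$, which have degree $3$, and let $W$ be the Fricke involution. The correspondences $p_i^*p_{i*}$ vary the two ends of a path, so they commute. Put
\[Z=(1-W)(3-p_1^*p_{1*})(3-p_2^*p_{2*})D.\]
By the choice of $I$, the coefficient of $I$ in $Z$ is $4$. The class of $Z$ is killed by $p_{1*}$, $p_{2*}$ and $1+W$. So a multiple of it lies in the new part of the Jacobian with root number $+1$, and it is torsion by Proposition~\ref{sign}. Lemma~\ref{gon} gives $3^a\ll\|Z\|\ll3^\ell$.

2) Change the basis of $\Z_3^2$ so that $y(\xi_0)$ is a unit. We can then choose $b$ in \eqref{theta} with $\tr(\beta\xi_0)=0$. Put $c'=c-v(N!)$, and form $\theta=\theta^1$ with $c'$ in place of $c$. It is a character of the group $A=U_{c'-2L-1}/U_{c'}$, whose order is bounded. Let
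\[\tau=\sum_{g\in A}\mathrm{Tr}_{\Q(\theta)/\Q}(\theta(g))\,g\in\Z[A].\]
This is $|A|$ times the projector onto the characters $\theta^u$.

Let $P\in X(3^{c'})$ be the point given by our basis, and $D$ its Galois orbit. Then
\[\deg D\ll3^\ell\,[\LL:\LL\cap3^cM_2(\Z_3)]\le3^{\ell+c-s}.\]
Put $Z=\tau D$. If $g\in A$ carries $P$ into $D$, then $g$ is represented by some $\tilde g\in\GG\cap U_{c'-2L-1}$. We have $N!\log\tilde g\in\LL$, so $\tr(\beta\log\tilde g)\in3^{c'}\Z_3$, and hence $\theta(g)=1$. The coefficient of $P$ in $Z$ is therefore positive.

No $\theta^u$ factors through the determinant, so $Z$ has degree zero on each component. As a module for $\GL_2(\Z_3)\times G_\Q$, the Tate module of the Jacobian of $X(3^{c'})$ is a sum of the spaces $\pi_g^{U_{c'}}\otimes V_g$. (Here $\pi_g$ is the local component at $3$ or its contragredient, according to convention; the set of characters $\theta^u$ is stable under inversion.) By the Corollary, the image of $\tau$ in the Jacobian has finitely many rational points. Since $\tau Z=|A|Z$, the class of $Z$ is torsion. Lemma~\ref{gon} gives $3^{4c}\ll3^{\ell+c-s}$.
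\end{proof}

\subsection{Lie lattices and the degree of a torsion point}

The next lemma uses only the two assertions of Theorem~\ref{ineq}, and the facts that $\LL$ is a Lie lattice and that its elements have integral eigenvalues. All of these are preserved by transposition.

\begin{lem}\label{lie}
Suppose that in some basis $x(\LL)=3^\alpha\Z_3$ and $y(\LL)\subset3^\alpha\Z_3$. Put $\LL'=\{\xi\in\LL\mid x=0\}$ and define $\eta\ge0$ by $h(\LL')=3^\eta\Z_3$. Then $\ell\ge\alpha+\eta-O(1)$.
\end{lem}

\begin{proof}
We omit the terms $O(1)$. Rescale the basis so that $x(\LL)=\Z_3$ and $y(\LL)\subset3^{2\alpha}\Z_3$. Then $\LL=\Z_3\xi_1\oplus\LL'$ with $\xi_1=\mat{h_1}1{y_1}{t_1}$. For $\xi=\mat h0yt\in\LL'$, both $h$ and $t$ are integral, and
\begin{equation}\label{br}
[\xi_1,\xi]-(t-h)\xi_1=\begin{pmatrix}y-h_1(t-h)&0\\(t_1-h_1)y-2y_1(t-h)&*\end{pmatrix}\in\LL'.
\end{equation}
If $\alpha\ge0$, then $h_1$ and $t_1$ are integral, and \eqref{br} gives
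\begin{equation}\label{ht}
v(h_1t)\ge\min(\eta,2\alpha)\qquad(\xi\in\LL').
\end{equation}

\emph{Case $\eta\le\alpha$.} Theorem~\ref{ineq}, 1) gives $\ell\ge2\alpha\ge\alpha+\eta$.

\emph{Case $\alpha<\eta<2\alpha$.} By \eqref{ht}, the diagonal parts of any two elements of $\LL$ form a $2\times2$ matrix with determinant in $3^\eta\Z_3$. Let $s_0$ be the least valuation of a diagonal entry. If $s_0\ge\eta/2$, put $s=\lfloor\eta/2\rfloor$ and $\xi_0=\mat0001$. Otherwise put $s=s_0$, and let $3^s\xi_0$ be a diagonal part attaining it. In both cases all diagonal parts lie in $3^s\Z_3\xi_0+3^{\eta-s}M_2(\Z_3)$.

If $\xi_0$ is not scalar modulo $3$, apply Theorem~\ref{ineq}, 2) in the original basis with $c=\min(\alpha,\eta-s)$. It gives $\ell\ge\min(3\alpha,2\eta)\ge\alpha+\eta$.

If $\xi_0$ is scalar modulo $3$, then $v(h_1)=s$. Rescale so that $x(\xi_1)=3^s$. Now $3^{-s}\xi_1$ is integral and not scalar modulo $3$, and $\LL'\subset3^{\eta-s}M_2(\Z_3)$ by \eqref{ht}. So $\ell\ge3\eta-2s\ge\alpha+\eta$.

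\emph{Case $\eta\ge2\alpha$.} Conjugate by a lower unipotent matrix so that $\xi_1$ becomes $\mat01{-\Delta}{\vartheta}$, where $\Delta=\det\xi_1$ and $\vartheta=\tr\,\xi_1$. This does not change the diagonal entries on $\LL'$. In the new basis, the upper left entry of \eqref{br} shows that $v(y)\ge\eta$ on $\LL'$. The lower left entry then shows that $v(\Delta t)\ge\eta$ on $\LL'$. Put
\[e=\bigl\lfloor\tfrac12\min(v(\Delta),\eta)\bigr\rfloor,\qquad u=\min(v(\vartheta),e),\qquad q=\min_{\LL'}v(t).\]
Then $q\ge\eta-2e-1$. Rescale so that $x(\xi_1)=3^e$, and write $E_{22}=\mat0001$. We get
\[\xi_1\in\vartheta E_{22}+3^eM_2(\Z_3),\qquad\LL'\subset3^q\Z_3E_{22}+3^{\eta-e}M_2(\Z_3).\]

If $q\le u$, apply Theorem~\ref{ineq}, 2) with $(\xi_0,s,c)=(E_{22},q,e)$. It gives $\ell\ge3e+q\ge\eta+e$.

If $q>u$, put $j=\min(q-u,\eta-2e)$ and take $(\xi_0,s,c)=(3^{-u}\xi_1,u,e+j)$. This gives
\[\ell\ge3e+u+3j\ge\eta+e+2j.\]

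We are done if $\alpha\le e$. If $\alpha>e$, then $v(\Delta)\le2e+1<2\alpha$, so the original entries satisfy $v(h_1t_1)=v(\Delta)$. Moreover $v(t_1)\ge u$, since otherwise $v(h_1)=v(t_1)$ and $v(\Delta)<2e$. Hence $v(h_1)\le2e+1-u$, and \eqref{ht} yields $q-u\ge2\alpha-2e-1\ge\alpha-e$. So $q>u$ and $j\ge\alpha-e$, and again $\ell\ge\alpha+\eta$.
\end{proof}

\begin{thm}\label{main}
There is an effective absolute constant $C$ with the following property. Let $F$ be a number field of degree $d$, and $E$ an elliptic curve over $F$ without CM over $\overline\Q$. If $E(F)$ has a point of order $3^n$, then
\[3^n\le Cd^{2/3}.\]
\end{thm}

\begin{proof}
We may assume $n=2k$ with $k\geq1$. In a suitable basis of $V$, the group $G_F$ acts by matrices in $1+\mathfrak u$, where
\[\mathfrak u=\begin{pmatrix}3^{2k}\Z_3&3^k\Z_3\\3^k\Z_3&\Z_3\end{pmatrix}.\]
The lattice $\mathfrak u$ is closed under multiplication and transposition. If $\exp\xi$ with $\xi\in\LL$ lies in the image of $G_F$ in $\GG$, then $\exp\xi\in1+\mathfrak u$; the sign is forced because its eigenvalues are $1$ modulo $3$. Hence $\xi\in\mathfrak u$, and so
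\[d\ge3^\ell\,[\LL:\LL\cap\mathfrak u].\]
After transposing if necessary, Lemma~\ref{lie} applies in this basis. The image of $\LL$ under $(h,x)$ has covolume $3^{-\alpha-\eta}$, and that of $\mathfrak u$ has covolume $3^{-3k}$. Therefore $d\ge3^{\ell+3k-\alpha-\eta}\gg3^{3k}$.
\end{proof}

\begin{cor}
Every non-cuspidal point of $X_1(3^n)$ without CM has degree $\gg3^{3n/2}$. In particular, for large $n$ all non-cuspidal points of least degree have CM.
\end{cor}

\noindent{\bf Remark.} The exponent $2/3$ is the limit of this method. At level $3^{2c}$ the twists of Theorem~\ref{twist} have a character of conductor $3^c$, so they only reach a quotient of $X_1(3^{2c})$ of index about $3^{3c}$. To get the exponent $1/2$ in this way one would have to control the other forms with non-trivial character.

\subsection{Proof of Theorem~\ref{twist}}\label{proof}

We construct a global class and show that it is not Hodge--Tate at $3$. The obstruction is a sum of two terms with different absolute values, a device familiar from the work of Kurihara \cite{kur} on supersingular curves.

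Let $\CC$ be the completion of $\overline\Q_3$. Choose primitive $3^k$-th roots of unity $\zeta_k$ with $\zeta_{k+1}^3=\zeta_k$, and put
\[K_k=\Q_3(\zeta_k),\qquad\pi_k=\zeta_k-1,\qquad r_k=|\pi_k|.\]
Let $\widehat K$ be the completion of $K_\infty=\bigcup K_k$, and $R_k:\widehat K\to K_k$ Tate's normalized trace. Put $G=G_{K_1}$ and $H=G_{K_\infty}$. The group $G/H$ is generated by $\gamma:\zeta_k\mapsto\zeta_k^4$. We call a cocycle on $G$ \emph{inflated} if it vanishes on $H$.

For a finite extension $B$ of $\Q_3$ we give $B\otimes_{\Q_3}\CC$ the tensor product norm, with $G$ acting on the second factor. This norm is submultiplicative and $G$-invariant. The estimates (A1)--(A5) are recalled in the appendix.

\begin{lem}\label{ah}
Let $c\ge1$ and $1<\kappa<3$. There is $a\in\widehat K$ with $|a|\le\kappa$ and
\[R_k(a)=\frac{\zeta_k+1}{\zeta_k-1}\qquad(1\le k\le c)\]
which has the following property. For each character $\chi$ of $(\Z/3^c)^\times$ of $3$-power order, there are a cocycle $w_\chi:G_S\to\Z_3[\chi](\omega\chi)$ and an element $y_\chi\in\Q_3(\chi)\otimes\CC$ of norm at most $\kappa$, such that $w_\chi|_G-\partial y_\chi$ is inflated and takes the value $a$ at $\gamma$. Moreover $w_1$ is non-zero in $H^1(G_S,\mu_3)$.
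\end{lem}

\begin{proof}
Put $\rho=(\zeta_c+1)/(\zeta_c-1)$. By the Artin--Hasse formulas \cite{ah}, the map $u\mapsto3^{-c}\mathrm{Tr}_{K_c/\Q_3}(\rho\log u)$ on the units of $K_c$ takes values in $\Z_3$. Extend it to a character $\phi:G_{K_c}\to\Z_3$ which is odd under $\zeta_c\mapsto\zeta_c^{-1}$. The image of $\phi$ in $H^1(K_c,\CC)$ is $\pm3^{-c}\rho\log\chi_{\rm cyc}$ (see \cite[Ch.~II, \S1.4]{kato}).

By (A4), $\phi-\partial y$ vanishes on $H$ for some $y$ with $|y|\le\kappa$. Let $a$ be its value at $\gamma^{3^{c-1}}$. After multiplying $\phi$ by a unit we have $R_c(a)=\rho$. The values $R_k(a)$ for $k<c$ follow from
\begin{equation}\label{geom}
\frac{\zeta_{k+1}+1}{\zeta_{k+1}-1}=\frac{\zeta_k+1}{\zeta_k-1}+\frac{2(\zeta_{k+1}+\zeta_{k+1}^2)}{\pi_k}.
\end{equation}

Now take the corestriction to $G$, with coefficients twisted by $\chi$. On cochains this does not increase norms. It takes the cocycle with value $a$ at $\gamma^{3^{c-1}}$ to the inflated cocycle with value $a$ at $\gamma$. Since $\phi$ is odd, its corestriction comes from $H^1(\Q_3,\Z_3[\chi](\omega\chi))$.

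This last module is free of rank one. By \eqref{h2}, the Kummer class of $3$ lifts to $H^1(G_S,\Z_3[\chi](\omega\chi))$. The lift generates the local module, because $3$ is not a cube in $\Q_3$. So our local class comes from a global class $w_\chi$.

Finally, if $w_1$ were divisible by $3$, then (A2) and (A4) would give $|R_1(a)|\le\kappa r_1^{-1}/3$. But $|R_1(a)|=r_1^{-1}$.
\end{proof}

Let $\psi$ be the character of $f$. Roe \cite{roe} proved that the slopes of $U_3$ on overconvergent $3$-adic forms of tame level $1$ and even weight $\mathbf k$ are pairwise distinct whenever $|\mathbf k(4)-1|>1/3$. This applies to $\mathbf k(x)=x^2\psi(x)$. Hence the coefficients of $f$ lie in $B=\Q_3(\psi)=K_{m-1}$, and $V_f$ is defined over $B$.

Write $V_{f\otimes\chi}=V\otimes\chi$, where $V$ is $V_f$ or $V_f\otimes\omega$, and where $\chi$ now denotes a character of order $3^{c-1}$. Put
\[B'=\Q_3(\chi)=K_{c-1},\qquad n=c-2,\qquad r=r_c.\]
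Thus $r_{c-1}=r^3$ and $r_n=r^9$. We call a quantity \emph{negligible} if its norm is at most $r_{m-1}r^{-O(1)}$, and we write $\approx$ for equality up to negligible terms. Since $r_{m-1}=r^{3^{c-m+1}}$, we can choose $L$ so that every negligible quantity below is less than any prescribed power of $r$. We take $\kappa$ arbitrarily close to $1$.

By Ribet's lemma \cite{ribet}, $V$ has a lattice $T$ whose reduction is a non-split extension $0\to1\to\overline T\to\omega\to0$. The residue field is $\F_3$, so the class of this extension is $\pm w_1$. Thus $T$ has a basis $e_1,e_2$ in which $g\in G$ acts by $\mat1{w_1(g)}01$ modulo $\pi_{m-1}$. By \eqref{h2} there is a cocycle
\[z=z_1e_1+z_2e_2:G_S\to T\otimes\chi,\qquad z_2\equiv w_\chi\pmod{\pi_{m-1}}.\]
We shall show that $z$ is non-zero in $H^1(G,(V\otimes\chi)\otimes_{\Q_3}\CC)$. Classes in $H^1_f$ vanish there, so the theorem will follow from Proposition~\ref{sign}, 1).

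\medskip\noindent\emph{Step 1: two bases.}
The group $H$ fixes $e_1$ and $e_2-y_1e_1$ up to negligible terms. By (A4), $V\otimes_{\Q_3}\CC$ has an $H$-invariant basis $d_1\approx e_1$, $d_2\approx e_2-y_1e_1$ over $B\otimes\CC$. In this basis $\gamma$ has matrix $\approx\mat1a01$.

Put $x=(\gamma-1)^{-1}(a-R_na)\in\ker R_n$. In the basis $d_1,\ d_2-xd_1$, the matrix of $\gamma$ is $\approx\mat1{R_na}01$, and $|R_na|=r^{-9}$. By (A5), there is an $H$-invariant basis
\[f_1\approx d_1,\qquad f_2\approx d_2-xd_1\]
in which $\gamma$ has a matrix $U\approx\mat1{R_na}01$ with entries in $B\otimes K_n$.

Write $x=x_0+x_1$ with $x_0=R_{c-1}x$. By (A2) and (A3), $|x_1|\le\kappa r^{-9}$. By \eqref{geom} and (A3),
\[x_0=\pi_n^{-2}(2\zeta_{c-1}+\zeta_{c-1}^2)+(\text{a term of norm}\le r^{-9}).\]
As $|2+\zeta_{c-1}|=r^3$, we obtain
\begin{equation}\label{x0}
|x_0|=r^{-15}.
\end{equation}

\noindent\emph{Step 2: the class of $z$.}
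Consider $z-\partial(y_\chi d_2)$. Its coordinate on $d_2$ is $\approx w_\chi-\partial y_\chi$, and its coordinate on $d_1$ has norm at most $\kappa^{O(1)}$. On $H$ both coordinates are cocycles, and the one on $d_2$ is negligible. Apply (A4) to each. We find that $z$ is cohomologous to an inflated cocycle whose value at $\gamma$ is $\approx a'd_1+ad_2$, with $\|a'\|\le\kappa^{O(1)}$. In the other basis this value is
\begin{equation}\label{b}
b_1f_1+b_2f_2,\qquad b_1\approx a'+xa,\quad b_2\approx a.
\end{equation}

\noindent\emph{Step 3: a Gauss sum functional.}
Put $\mathcal A=B'\otimes K_{c-1}$, and let $\tilde\gamma$ be the operator $\chi(4)\otimes\zeta_{c-1}\gamma$ on $\mathcal A$. Define $B'$-linear maps $P:B'\otimes\widehat K\to\mathcal A$ and $\nu:\mathcal A\to B'$ by
\[P(u)=R_{c-1}(\zeta_c^{-1}u),\qquad\nu(1\otimes\zeta_{c-1}^j)=\chi(1+3j)^{-1}.\]
The map $\nu$ is well defined because $\chi$ is primitive. One checks directly that
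\[P\circ(\chi(4)\otimes\gamma)=\tilde\gamma\circ P,\qquad\nu\circ\tilde\gamma=\nu.\]
Also $\|P\|\le r^{-3}$, and $P(a)=2/\pi_{c-1}$ by \eqref{geom}. We claim that $\|\nu\|=1$ and that
\begin{align}
u-\nu(u)&\in(\tilde\gamma-1)\{u'\mid\|u'\|\le r^{-3}\|u\|\}&&(u\in\mathcal A),\label{div}\\
|\nu(u)|&=|u|&&(u\in1\otimes K_{c-1}).\label{iso}
\end{align}

To see this, put $\varpi=\chi(4)^{-1}-1$. By (A1), $\tilde\gamma-1$ differs from multiplication by $\chi(4)(1\otimes\pi_{c-1}-\varpi\otimes1)$ by an operator of norm at most $r^6$. Write $u$ as a polynomial in $1\otimes\pi_{c-1}$ over $B'$, of degree less than $[K_{c-1}:\Q_3]$. Its norm is the Gauss norm of radius $r^3=|\varpi|$. Division with remainder gives
\[u=u(\varpi)+(\tilde\gamma-1)u'+u'',\qquad\|u'\|\le r^{-3}\|u\|,\quad\|u''\|\le r^3\|u\|.\]
Iterating and applying $\nu$, we get \eqref{div} and $|\nu(u)-u(\varpi)|\le r^3\|u\|$. On $1\otimes K_{c-1}$ the map $u\mapsto u(\varpi)$ is an isomorphism of fields, which proves \eqref{iso}.

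\medskip\noindent\emph{Step 4: the Hodge--Tate map.}
Let $\lambda:V\otimes_{\Q_3}\CC\to B\otimes\CC$ be the $G$-equivariant projection onto the part of weight $0$. Put $l_i=\lambda(f_i)\in B\otimes\widehat K$. The row $l=(l_1,l_2)$ satisfies $\gamma l=lU$, so $l_i\in B\otimes K_n$ by (A5). Define
\[\nu_i(u)=\nu(l_iu),\qquad\mu_i=\nu(l_i),\qquad M=\max(\|\nu_1\|,\|\nu_2\|).\]
We have $M>0$, because $l_1$ and $l_2$ generate the unit ideal. The number $\nu(1\otimes\zeta_n^j)=\chi(1+9j)^{-1}$ is a $3^n$-th root of unity, and $B\subset K_n$. Therefore $\mu_i\in K_n$, that is,
\begin{equation}\label{mu}
|\mu_i|\in r^{9\Z}\cup\{0\}.
\end{equation}

The invariance of $\nu$ gives
\[\nu_i\bigl((\tilde\gamma-1)u'\bigr)=-\nu\bigl((\gamma l_i-l_i)\,\tilde\gamma u'\bigr).\]
Combine this with \eqref{div} and the shape of $U$. For some negligible $\delta$ we obtain
\begin{equation}\label{nu}
\|\nu_1-\mu_1\nu\|\le\delta M,\qquad\|\nu_2-\mu_2\nu\|\le\max(r^{-12}|\mu_1|,\,\delta M).
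\end{equation}
In particular $0<M\le r^{-12}\max(|\mu_1|,|\mu_2|)$.

\medskip\noindent\emph{Step 5: conclusion.}
If $z$ became a coboundary over $\CC$, then $l_1b_1+l_2b_2$ would lie in the image of $\chi(4)\otimes\gamma-1$ on $B'\otimes\widehat K$. Applying $\nu\circ P$, we would get
\begin{equation}\label{zero}
\nu_1(Pb_1)+\nu_2(Pb_2)=0.
\end{equation}
By \eqref{b}, we have $Pb_2\approx P(a)$ and $\|Pb_1-x_0P(a)\|\le\kappa^{O(1)}r^{-12}$. So by \eqref{nu}, the left side of \eqref{zero} equals
\[\mu_1\,\nu(x_0P(a))+\mu_2\,\nu(P(a))\]
up to two errors. One is at most $r^{-15}|\mu_1|$, and the other is a negligible multiple of $\max(|\mu_1|,|\mu_2|)$.

By \eqref{x0} and \eqref{iso}, the two displayed terms have absolute values $r^{-18}|\mu_1|$ and $r^{-3}|\mu_2|$. These are different by \eqref{mu}, because $9$ does not divide $15$. The larger one exceeds both errors. This contradicts \eqref{zero} and proves Theorem~\ref{twist}.\qed

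\appendix
\section{The estimates of Tate and Sen in the cyclotomic tower}

We record the standard estimates \cite{tate,bc} with the explicit constants used in \S\ref{proof}. They extend to $B\otimes\CC$ by means of an orthogonal basis of $B$.

\smallskip\noindent{\bf(A1)} \emph{For $k\ge2$ and $u\in K_k$, we have $|\gamma u-u|\le r_k^2|u|$.}

Indeed $\gamma\pi_k-\pi_k=\zeta_k\pi_{k-1}$, and $K_k$ has an orthogonal basis of powers of $\pi_k$.

\smallskip\noindent{\bf(A2)} \emph{We have $\|R_k\|\le r_k^{-1}$.}

Indeed $R_k$ is $K_k$-linear, and it preserves integers because it sends each root of unity to itself or to $0$.

\smallskip\noindent{\bf(A3)} \emph{For $k\ge2$, the operator $\gamma-1$ is invertible on $\ker R_k$, with inverse of norm at most $r_k^{-2}$. For $u\in K_k$ and $i=1,2$,}
\[\Bigl|(\gamma-1)^{-1}(\zeta_{k+1}^iu)-\frac{\zeta_{k+1}^iu}{i\pi_k}\Bigr|\le|u|.\]

The inequality follows from (A1), since $(\gamma-1)(\zeta_{k+1}^iu)=\zeta_{k+1}^i(\zeta_k^i\gamma u-u)$. For the norm, use (A2) and write $1-R_k$ as the sum over $j\ge k$ and $i=1,2$ of the maps $u\mapsto\zeta_{j+1}^iR_j(\zeta_{j+1}^{-i}u)$.

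\smallskip\noindent{\bf(A4)} \emph{Let $\kappa>1$. A continuous cocycle $H\to B\otimes\CC$ bounded by $\epsilon$ is the coboundary of an element of norm at most $\kappa\epsilon$. If $\kappa\epsilon<1$, a continuous cocycle $H\to\GL_2(B\otimes\CC)$ within $\epsilon$ of $1$ is trivialized by a matrix within $\kappa\epsilon$ of $1$.}

See \cite[\S3.2]{tate} and \cite[\S3.2]{bc}.

\smallskip\noindent{\bf(A5)} Fix $n\ge2$. On matrices over $B\otimes\widehat K$ use the submultiplicative norm
\[\|X\|'=\max\bigl(\|X_{11}\|,\ \|X_{22}\|,\ r_n^5\|X_{12}\|,\ r_n^{-5}\|X_{21}\|\bigr).\]
\emph{Suppose $U=U_1+U_2$, where $U_1$ has entries in $B\otimes K_n$, $\|U_1-1\|'\le r_n^4$ and $\|U_2\|'\le r_n^7$. Then there is a matrix $Q$ with $\|Q-1\|'\le r_n^{-3}\|U_2\|'$ such that $Q^{-1}U\gamma(Q)$ has entries in $B\otimes K_n$. If $U_2=0$, every row $l$ with $\gamma l=lU$ has entries in $B\otimes K_n$.}

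Put $X=-(\gamma-1)^{-1}(1-R_n)U_2$, so that $\|X\|'\le r_n^{-3}\|U_2\|'$. Then $(1+X)^{-1}U\gamma(1+X)$ differs from $U_1+R_nU_2$ by at most $r_n\|U_2\|'$, and we iterate. For the last assertion, $l'=(1-R_n)l$ satisfies $(\gamma-1)l'=l'(U-1)$. By (A3), the number $\max(\|l_1'\|,r_n^5\|l_2'\|)$ is at most $r_n^2$ times itself, so $l'=0$.

\begin{thebibliography}{99}
\bibitem{abr} D.~Abramovich, A linear lower bound on the gonality of modular curves, Int. Math. Res. Not. (1996), 1005--1011.
\bibitem{ah} E.~Artin and H.~Hasse, Die beiden Erg\"anzungss\"atze zum Reziprozit\"atsgesetz der $l^n$-ten Potenzreste im K\"orper der $l^n$-ten Einheitswurzeln, Abh. Math. Sem. Univ. Hamburg 6 (1928), 146--162.
\bibitem{bc} L.~Berger and P.~Colmez, Familles de repr\'esentations de de Rham et monodromie $p$-adique, Ast\'erisque 319 (2008), 303--337.
\bibitem{bh} C.~Bushnell and G.~Henniart, \emph{The local Langlands conjecture for $\GL(2)$}, Springer, 2006.
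\bibitem{cp} P.~L.~Clark and P.~Pollack, Pursuing polynomial bounds on torsion, Israel J. Math. 227 (2018), 889--909.
\bibitem{dkss} M.~Derickx, S.~Kamienny, W.~Stein and M.~Stoll, Torsion points on elliptic curves over number fields of small degree, Algebra Number Theory 17 (2023), 267--308.
\bibitem{ds} M.~Derickx and M.~Stoll, Prime order torsion on elliptic curves over number fields. Part I: Asymptotics, arXiv:2505.14109.
\bibitem{ddms} J.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.
\bibitem{hs} M.~Hindry and J.~Silverman, Sur le nombre de points de torsion rationnels sur une courbe elliptique, C. R. Acad. Sci. Paris 329 (1999), 97--100.
\bibitem{kato} K.~Kato, Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\rm dR}$, Lecture Notes in Math. 1553 (1993), 50--163.
\bibitem{kato2} K.~Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, Ast\'erisque 295 (2004), 117--290.
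\bibitem{kur} M.~Kurihara, On the Tate Shafarevich groups over cyclotomic fields of an elliptic curve with supersingular reduction I, Invent. Math. 149 (2002), 195--224.
\bibitem{mazur} B.~Mazur, Modular curves and the Eisenstein ideal, Publ. Math. IH\'ES 47 (1977), 33--186.
\bibitem{merel} L.~Merel, Bornes pour la torsion des courbes elliptiques sur les corps de nombres, Invent. Math. 124 (1996), 437--449.
\bibitem{nek} J.~Nekov\'a\v r, Some consequences of a formula of Mazur and Rubin for arithmetic local constants, Algebra Number Theory 7 (2013), 1101--1120.
\bibitem{parent} P.~Parent, Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres, J. reine angew. Math. 506 (1999), 85--116.
\bibitem{ribet} K.~Ribet, A modular construction of unramified $p$-extensions of $\Q(\mu_p)$, Invent. Math. 34 (1976), 151--162.
\bibitem{roe} D.~Roe, The $3$-adic eigencurve at the boundary of weight space, Int. J. Number Theory 10 (2014), 1791--1806.
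\bibitem{rohr} D.~Rohrlich, On $L$-functions of elliptic curves and cyclotomic towers, Invent. Math. 75 (1984), 409--423; $L$-functions and division towers, Math. Ann. 281 (1988), 611--632.
\bibitem{serre} J.-P.~Serre, \emph{Abelian $l$-adic representations and elliptic curves}, Benjamin, 1968.
\bibitem{serre3} J.-P.~Serre, \emph{\OE uvres}, Vol.~III, Springer, 1986.
\bibitem{tate} J.~Tate, $p$-divisible groups, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, 158--183.
\end{thebibliography}
\end{document}
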